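\documentclass{amsart}
\usepackage{enumerate}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{mtheorem}{Theorem}
\renewcommand{\themtheorem}{\Alph{mtheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{setting}[theorem]{Setting}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\e}{\varepsilon}

\begin{document}

\title[The connectedness locus of the H\'enon family]
{Compact components of the connectedness locus for complex H\'enon maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary: 37F80; Secondary: 37F46, 37C29}
\keywords{Complex H\'enon map, connectedness locus, unstable critical point, hyperbolic component}

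\begin{abstract}
In this paper, we study the set $\M$ of parameters for which the complex H\'enon map
$H_{c,b}(x,y)=(x^2+c-by,x)$ has a connected Julia set.
The first theorem shows that $\M$ has infinitely many compact components with non-empty interior.
They consist of dissipative maps and accumulate at every boundary point of the Mandelbrot set.
In particular $\M$ is disconnected, as conjectured by Ishii.
The second theorem finds hyperbolic maps in such components.
These maps have connected Julia sets but cannot be deformed to polynomials of one variable through hyperbolic maps.
\end{abstract}

\maketitle

\setcounter{section}{-1}

\section{Introduction}

A starting point of the theory of quadratic polynomials is the theorem of Douady and Hubbard \cite{DH} that the Mandelbrot set $\mathbf{M}$ is connected.
In dimension two, the quadratic family is replaced by the H\'enon family
$$H_{c,b}(x,y)=(x^2+c-by,\,x),\qquad (c,b)\in\C\times\C^*,$$
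and the Mandelbrot set by the \emph{connectedness locus}
$$\M=\{(c,b):\text{the Julia set $J$ of $H_{c,b}$ is connected}\}.$$
Bedford and Smillie \cite{BS6} characterized the dissipative maps in $\M$ by the absence of critical points of the Green function on unstable manifolds.
The perturbations of hyperbolic polynomials studied by Forn\ae ss--Sibony \cite{FS} and Hubbard--Oberste-Vorth \cite{HO} give open subsets of $\M$ attached to the line $b=0$.
Ishii \cite[Conjecture 1]{List} conjectured that $\M$ is disconnected.
The supporting result quoted there is that the real slice $\M\cap\mathbb{R}^2$ is disconnected, which does not exclude that its pieces are joined through non-real parameters.
We prove the conjecture, and show that connectedness fails already for arbitrarily small Jacobians.

Part of our method has a counterpart in real bifurcation theory.
Following Palis--Takens \cite{PT}, Kiriki and Soma \cite{KS} rescaled the return map near a cubic homoclinic tangency to a polynomial of one variable.
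They then used the two parameters to move two folds of an unstable manifold independently with respect to the stable leaves, and so put both folds in prescribed positions at once.
Like them, we move two folds with two parameters, here for $H_{c,b}$ near a postcritically finite polynomial $x^2+c_0$, with fixed points $\alpha$ and $\beta$.
There are three steps.
\begin{enumerate}[(i)]
\item The unstable manifolds fold near $x=0$ in two groups, distinguished by the sign in $y\approx\pm\sqrt{-c_0}$.
The parameters $c,b$ move the two groups independently.
When both are sent into a trapping region, $J$ is connected.
\item A fold is accompanied by further folds, at distances proportional to $(b/2\beta)^k$.
\item The set of points with bounded forward orbit is pinched along the stable manifold of $\alpha$, and is asymptotically invariant there under multiplication by $2\alpha$.
If $b/2\beta$ is sufficiently independent of $2\alpha$, a fold cannot reach a pinch unless one of its companions escapes to infinity.
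\end{enumerate}
For a polynomial, the critical value passes freely through such pinches.
For a H\'enon map, step (iii) turns them into walls in the parameter space.

Our first result is the following.

\begin{mtheorem}\label{main_a}
Let $c_*$ be any point of $\partial\mathbf{M}$ and $\mathcal{N}$ any neighborhood of $(c_*,0)$ in $\C^2$.
Then there exists a bounded open set $\mathcal{U}$ with $\mathrm{Cl}(\mathcal{U})\subset\mathcal{N}\setminus\{b=0\}$ such that $\partial\mathcal{U}\cap\M=\emptyset$ and $\mathcal{U}\cap\M$ is a compact set with non-empty interior.
In particular, for every $r>0$, the locus $\M$ has infinitely many compact connected components with non-empty interior in $\{0<|b|<r\}$.
\end{mtheorem}

Here $J=\partial K^+\cap\partial K^-$, where $K^+$ and $K^-$ are the sets of points with bounded forward and backward orbits respectively.

\begin{remark}
One often adds $\mathbf{M}\times\{0\}$ to $\M$.
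Since $\mathrm{Cl}(\mathcal{U})$ misses the line $b=0$, the enlarged locus has the same compact components.
Theorem \ref{main_a} also shows that it is not locally connected at any point of $\partial\mathbf{M}\times\{0\}$.
\end{remark}

The trapping region of step (i) has a second application.
A \emph{hyperbolic component} is a connected component of the set of $(c,b)\in\C\times\C^*$ such that $H_{c,b}$ is uniformly hyperbolic on $J$.

\begin{mtheorem}\label{main_b}
The set $\mathcal{U}$ in Theorem \ref{main_a} can be chosen so that $\mathcal{U}\cap\M$ contains a hyperbolic component.
Hence there are infinitely many hyperbolic components which consist of maps with connected Julia sets and are relatively compact in $\C\times\C^*$.
\end{mtheorem}

\begin{remark}
The hyperbolic components obtained in \cite{FS,HO} reach the line $b=0$, and those of Theorem \ref{main_b} do not.
Ishii \cite{I} found a cubic hyperbolic H\'enon map which is not conjugate to a perturbation of any expanding polynomial.
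Our statement concerns deformations, and we make no claim about conjugacy.
\end{remark}

\begin{remark}
Several earlier ideas are used.
The hierarchy of folds at the scales $|b|^k$ appears in Benedicks--Carleson \cite{BC}.
Benedicks and Palmisano \cite{BP} used the two parameters of the real family to obtain two coexisting strange attractors.
The rescaling of parameters at a postcritically finite polynomial is that of Tan Lei \cite{T}, and the boundary value problems of Section \ref{local} go back to Shilnikov \cite{Sh}.
The role of the stable and unstable multipliers at a tangency was recognized by Palis \cite{Pa}.
\end{remark}

\section{Initial settings}

\subsection{Orbits and unstable critical points}

We write $P=(c,b)$ and use the maximum norm on $\C^2$.
An orbit of $H_P$ is identified with a sequence $(x_j)$, the point at time $j$ being $(x_j,x_{j-1})$.
Orbits and tangent vectors along them satisfy
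\begin{equation}\label{rec}
x_{j+1}=x_j^2+c-bx_{j-1},\qquad \xi_{j+1}=2x_j\xi_j-b\xi_{j-1}.
\end{equation}
The Green function $G^+=\lim 2^{-j}\log^+|x_j|$ is continuous in the point and the parameter.
It is positive and pluriharmonic outside $K^+$.
We use the following criterion.

\begin{theorem}[Bedford--Smillie \cite{BS6}]\label{thm_BS}
Let $0<|b|<1$ and let $p$ be a saddle periodic point.
Then $J$ is connected if and only if the restriction of $G^+$ to $W^u(p)\setminus K^+$ has no critical point.
\end{theorem}

Such a critical point is an isolated zero of a holomorphic $1$-form, so it survives small changes of $P$.
Thus $\M$ is closed in $\{0<|b|<1\}$.

\subsection{The limit polynomial}

For $c\notin[1/4,\infty)$, put $\beta(c)=(1+\sqrt{1-4c})/2$.
By Montel's theorem, the parameters $c$ for which the orbit of $0$ under $x^2+c$ lands on $\beta(c)$ form a dense subset of $\partial\mathbf{M}$.
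So it is enough to work in the following situation.

\begin{setting}\label{set}
We fix $f(x)=x^2+c_0$ with $c_0\neq-2$ and $f^{k_0}(c_0)=\beta$ for some $k_0\geq1$, where $\beta=\beta(c_0)$.
Let $\alpha$ be the other fixed point, and set
$$P_0=(c_0,0),\quad e=\sqrt{-c_0},\quad \sigma=2\beta,\quad \lambda=2\alpha,\quad a=(f^{k_0})'(c_0).$$
Both fixed points are repelling, and the orbit of $0$ contains neither $\alpha$ nor a return to $0$.
In particular $a\neq0$.
The filled Julia set $K_f\subset\{|x|\leq2\}$ is connected and has empty interior.
We denote by $G_f$ the Green function of $f$.
We denote by $\kappa_\alpha,\kappa_\beta$ the Koenigs linearizing functions at $\alpha,\beta$, normalized to have derivative $1$ there, and by $g_\alpha,g_\beta$ the local inverses of $f$ fixing $\alpha,\beta$.
For $P$ near $P_0$ with $b\ne 0$, $\beta_P$ is the saddle fixed point of $H_P$ near $(\beta,\beta)$.
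\end{setting}

Three known facts about $f$ are needed.
\begin{enumerate}[(P1)]
\item The sum $S=\sum_{l\geq0}1/(f^l)'(c_0)$ is not zero, see \cite{DH,T,Le}.
\item The point $0$ has arbitrarily small open neighborhoods $Y$ with the following properties.
The set $V=\partial Y\cap K_f$ is finite.
Each $v\in V$ is sent to $\alpha$ by an iterate of $f$, and this iterate sends the germ of $\partial Y\setminus\{v\}$ at $v$ into the cycle of external rays landing at $\alpha$.
\item Every non-empty relatively open subset of $K_f$ has Hausdorff dimension greater than $1$.
\end{enumerate}
The sets $Y$ in (P2) are the critical pieces of the Yoccoz puzzle.
They shrink to $0$ by Yoccoz's theorem \cite{H,Mi}, because the critical orbit ends at $\beta$, which is outside the critical piece of depth one.
Fact (P3) follows from Zdunik's theorem \cite{Z}, since $c_0\neq0,-2$ and any such subset is mapped onto $K_f$ by an iterate of $f$.

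We also recall two elementary facts valid for $P$ near $P_0$.
\begin{enumerate}[(F1)]
\item If an orbit in $K^-$ has $|x_j|>3$, then $|x_i|$ increases to infinity for $i\geq j$.
\item If $\zeta\notin K_f$, then $G^+(x,y)\to G_f(x)$ as $P\to P_0$, uniformly for $x$ near $\zeta$ and $|y|\leq3$.
\end{enumerate}

\subsection{Good phases}

Consider the compact torus $\T=\C^*/\lambda^{\mathbb{Z}}$, and denote the class of $w\in\C^*$ by $[w]$.
Let
$$\mathcal{E}=\{[\kappa_\alpha(\zeta)]:\zeta\in U\setminus K_f\},$$
where $U$ is a small disc centered at $\alpha$.
This is a non-empty open set.
It does not depend on $U$, because $\kappa_\alpha\circ f=\lambda\kappa_\alpha$ and $K_f$ is completely invariant.
The set of \emph{good phases} is
$$\mathcal{G}=\Bigl\{\omega\in\T:\ \bigcup_{k\geq0}\omega^{-k}\mathcal{E}=\T\Bigr\}.$$

\begin{lemma}\label{lem_phase}
The set $\mathcal{G}$ is open, and its complement is contained in a countable union of real analytic curves.
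If $\omega\in\mathcal{G}$ and $(w_k)$ is a convergent sequence in $\T$, then $w_k\omega^k\in\mathcal{E}$ for infinitely many $k$.
\end{lemma}
\begin{proof}
If $\omega\in\mathcal{G}$, finitely many of the open sets $\omega^{-k}\mathcal{E}$ cover $\T$, and this persists for nearby $\omega$.
By Kronecker's theorem, the positive powers of $\omega$ are dense unless $\omega$ lies in the kernel of a non-trivial character.
This gives the second claim.
Finally, let $w=\lim w_k$ and take $k'$ with $w\omega^{k'}\in\mathcal{E}$.
Since $\T$ is compact, $\omega^{k}\to1$ along a sequence $k\to\infty$.
Along it, $w_{k'+k}\,\omega^{k'+k}\to w\omega^{k'}$.
\end{proof}

\section{Local representations near folds}\label{local}

\subsection{Tracks}

\begin{definition}
A \emph{track} with constants $A,\theta>1$ is a piece $(\bar x_j)_{j\in I}$ of an orbit of $f$ in $K_f$ such that
$$|(f^l)'(\bar x_j)|\geq A^{-1}\theta^l\qquad\text{whenever } l\geq0 \text{ and } j,\,j+l\in I.$$
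It is \emph{finite} if $I=\{1,\dots,N\}$, \emph{forward} if $I=\{1,2,\dots\}$, and \emph{backward} if $I=\{\dots,-1,0\}$ and $\bar x_0=0$.
\end{definition}

The last term of a track may be $0$, but the other terms are bounded away from $0$.
Each family of tracks used below consists of at most two long stretches near $\beta$ or $\alpha$, together with a bounded number of other terms.
Apart from the last term, these stay away from $0$.
Such a family has common constants.

\begin{lemma}\label{lem_track}
Given $A,\theta$, there are $\rho,C>0$ such that the following holds for all tracks with these constants and all $P$ with $|P-P_0|<\rho$.
\begin{enumerate}[\rm (i)]
\item For a finite track, $|\tau|<1$ and $|\zeta-\bar x_N|<\rho$, there is a solution of \eqref{rec} with $x_0=\tau$, $x_N=\zeta$ and
$|x_j-\bar x_j|\leq C(|P-P_0|+|\zeta-\bar x_N|)$ for $j\geq 1$.
We put $X(\tau,\zeta)=x_1$.
\item For a forward track and $|\tau|<1$, there is a solution with $x_0=\tau$ and $|x_j-\bar x_j|\leq C|P-P_0|$ for $j\geq1$.
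We put $X(\tau)=x_1$.
\item For a backward track and $|\tau|<\rho$, there is a solution with $x_0=\tau$ and $|x_j-\bar x_j|\leq C(|P-P_0|+|\tau|)$.
We put $h(\tau)=x_{-1}$.
\end{enumerate}
Each solution is holomorphic in all the data, and is the only one with its boundary values within distance $3C\rho$ of the track.
In {\rm (i)} and {\rm (ii)},
\begin{equation}\label{dtau}
\partial_\tau X=\frac{b}{2X}\,(1+O(b)).
\end{equation}
In {\rm (i)}, let $g$ be the branch of $f^{-(N-1)}$ with $g(\bar x_N)=\bar x_1$.
If $N|P-P_0|\leq1$, then
\begin{equation}\label{dzeta}
\partial_\zeta X=g'(\zeta)\bigl(1+O(N|P-P_0|)\bigr).
\end{equation}
\end{lemma}

The proof is routine and is given in the Appendix.
For a finite track we set
$$D=(f^{N-1})'(\bar x_1),\qquad \gamma(\zeta)=D\,(g(\zeta)-\bar x_1),$$
and call $\gamma$ the \emph{normalized branch}.
It is univalent on $\{|\zeta-\bar x_N|<\rho\}$, with $\gamma(\bar x_N)=0$ and $\gamma'(\bar x_N)=1$.
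Hence these functions form a normal family with univalent limits.
Consider a sequence of parameters and of finite tracks with common constants and a common last point $\bar x$.
If $N|P-P_0|\to0$ and the normalized branches converge to $\gamma$, then \eqref{dzeta} gives
\begin{equation}\label{conv}
D\bigl(X(\tau,\zeta)-X(\tau,\bar x)\bigr)\longrightarrow\gamma(\zeta),
\end{equation}
uniformly in $\tau$ and locally uniformly in $\zeta$.

Suppose that a backward track converges to $\beta$ as $j\to-\infty$.
Then, for $\tau$ and $P-P_0$ small and $b\neq 0$, the orbit in (iii) remains near $\beta_P$ in the far past.
Thus the disc $\{(\tau,h(\tau))\}$ lies in $W^u(\beta_P)$.

\subsection{Offsets}

Let $h$ be as in (iii), and let $X(\tau)$ be either a function as in (ii) or $X(\tau,\zeta)$ with $\zeta$ fixed.
The function
$$\phi(\tau)=\tau^2+c-bh(\tau)-X(\tau)$$
compares the $H_P$-image of the disc with the curve $x=X(y)$.
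By \eqref{dtau} and Cauchy's estimates, $\phi'(0)=O(b)$, and $\phi''=2+O(b)$ on a fixed disc.
So $\phi$ has a unique critical point $\tau_0=O(b)$ there.
We call $\Theta(h,X)=\phi(\tau_0)$ the \emph{offset} of the fold.
It is holomorphic in $P$, and
\begin{equation}\label{parab}
\phi(\tau)=\Theta(h,X)+(\tau-\tau_0)^2(1+O(b)).
\end{equation}
Interpolating linearly between two pairs and differentiating the critical value, we get
\begin{equation}\label{compare}
\Theta(\tilde h,\tilde X)-\Theta(h,X)=-\int_0^1\bigl(b(\tilde h-h)+(\tilde X-X)\bigr)(\tau_s)\,ds,
\qquad \tau_s=O(b).
\end{equation}

\subsection{Renormalizations near folds}

After rescaling, the passage through a fold becomes a quadratic function.
If its critical value escapes under $f$, the Julia set of the H\'enon map is disconnected.

\begin{lemma}[Escape Lemma]\label{lem_escape}
Consider a sequence of parameters $P\to P_0$ with $b\neq0$, and a sequence of finite tracks with common constants and a common last point $\bar x$.
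Suppose that $N\to\infty$, that $N|P-P_0|\to0$, and that the normalized branches converge to $\gamma$.
Let $h$ be given by a fixed backward track converging to $\beta$.
If
$$D\,\Theta(h,X(\cdot,\bar x))\longrightarrow\gamma(\zeta_*)\qquad\text{for some }\zeta_*\notin K_f\text{ with }|\zeta_*-\bar x|<\rho,$$
then all but finitely many of the parameters lie outside $\M$.
\end{lemma}
\begin{proof}
We have $D\to\infty$.
Put $\tau=\tau_0+D^{-1/2}z$.
By \eqref{parab} and \eqref{conv},
$$D\bigl(\tau^2+c-bh(\tau)-X(\tau,\zeta)\bigr)\longrightarrow\gamma(\zeta_*)+z^2-\gamma(\zeta)$$
locally uniformly in $(z,\zeta)$.
Since $\gamma$ is univalent, the left-hand side vanishes on the graph of a holomorphic function of $z$ near $0$.
These functions converge to
$$\zeta(z)=\gamma^{-1}(\gamma(\zeta_*)+z^2).$$
On this graph, the orbit of $(\tau,h(\tau))$ has the same terms $x_0,x_1$ as the solution in Lemma \ref{lem_track}\,(i), so the two coincide.
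Therefore $x_N\to\zeta(z)$ uniformly near $z=0$, and $|x_{N-1}|\leq3$.

The map $z\mapsto(x_N,x_{N-1})$ parametrizes a disc in $W^u(\beta_P)$.
By (F2), for $z$ in a fixed small disc, the functions $G^+(x_N,x_{N-1})$ are eventually positive and harmonic, and they converge to $G_f(\zeta(z))$.
This limit is even and non-constant, so its complex derivative has an isolated zero at $z=0$.
By Hurwitz's theorem, $G^+$ eventually has a critical point on the disc.
Theorem \ref{thm_BS} completes the proof.
\end{proof}

\section{Two folds and two parameters}

From now on $\e$ denotes a sign, identified with $\pm1$.

\subsection{Folds and their companions}

The iterated preimages of any point of $K_f$ are dense in $K_f$.
Thus any such point has a backward orbit converging to $\beta$.
For each $\e$, fix a backward track $(\bar x_j)_{j\leq0}$ with $\bar x_{-1}=\e e$ which converges to $\beta$, and let $h_\e$ be the associated function.
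For each $k\geq2$, fix another backward track converging to $\beta$, which agrees with $(\bar x_j)$ for $j>-k$ and takes the value $-\bar x_{-k}$ at $j=-k$.
Let $h_{\e,k}$ be the associated function.

\begin{lemma}\label{lem_comp}
There are non-zero numbers $C_{\e,k}$, converging to a non-zero limit as $k\to\infty$, with the following property.
For fixed $k$ and $P\to P_0$,
$$\Theta(h_{\e,k},X)-\Theta(h_\e,X)=C_{\e,k}\,(b/\sigma)^k(1+o(1)),$$
uniformly over all $X$ given by tracks with common constants.
\end{lemma}
\begin{proof}
Let $(x_j)$ and $(x_j')$ be the solutions defining $h_\e(\tau)$ and $h_{\e,k}(\tau)$, where $\tau=O(b)$.
The differences $\delta_j=x_j'-x_j$ satisfy
$$\delta_0=0,\qquad \delta_{j+1}=(x_j+x_j')\delta_j-b\delta_{j-1},\qquad \delta_{-k}=-2\bar x_{-k}+o(1).$$
Induction on $i=1,\dots,k-1$ gives $\delta_{-i}=b\,\delta_{-i-1}(2\bar x_{-i})^{-1}(1+o(1))$.
Since $h_{\e,k}-h_\e=\delta_{-1}$, the formula follows from \eqref{compare} with
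$$C_{\e,k}=2\sigma\bar x_{-k}\prod_{i=1}^{k-1}\frac{\beta}{\bar x_{-i}}.$$
The product converges, because $\bar x_{-i}\to\beta$ exponentially fast.
\end{proof}

\subsection{Moving both folds}

Let $U_\beta$ be a small disc around $\beta$ on which $\kappa_\beta$ is univalent and $g_\beta$ is a contraction.
Let $Z$ be the set of $u\in U_\beta$ such that $f^{j-1}(u)=e$ for some $j=j(u)\geq1$.
Then $f^{j(u)}(u)=0$, and $Z$ is dense in $K_f\cap U_\beta$.
Put
$$Q(u)=(f^{j(u)})'(u)/\kappa_\beta'(u)\neq0.$$
For large $n$, let $y_n(u)$ be the point near $c_0$ with $f^{k_0}(y_n(u))=g_\beta^n(u)$.
As $n\to\infty$,
\begin{equation}\label{yn}
\sigma^n(y_n(u)-c_0)\to\kappa_\beta(u)/a,\qquad
\sigma^{-n}(f^{k_0+n+j(u)})'(y_n(u))\to aQ(u).
\end{equation}

Take distinct points $u_+,u_-\in Z$.
Let $W_\e=W_{\e,n}$ be the finite track which starts at $y_n(u_\e)$ and ends at $0$.
These tracks have common constants and lengths $N_\e=n+O(1)$.
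The last but one term of both is $e$.
We write $X_\e$, $D_\e$, $g_{\e,n}$, $\gamma_{\e,n}$ for the associated objects, and set
$$\Theta_\e(P)=\Theta(h_\e,X_\e(\cdot,0)),$$
$$\mu=\frac{\kappa_\beta(u_-)-\kappa_\beta(u_+)}{2ea}\neq0,\qquad L_\e=\mu aQ(u_\e)\neq 0.$$

\begin{lemma}\label{lem_param}
There is a constant $S'$ such that, as $n\to\infty$,
\begin{equation}\label{affine}
\sigma^n\Theta_\e\bigl(P_0+\sigma^{-n}(c',b')\bigr)\longrightarrow-\kappa_\beta(u_\e)/a+Sc'-(S'+\e e)b'
\end{equation}
locally uniformly in $(c',b')\in\C^2$.
For all large $n$, there is $P_n=(c_n,b_n)=P_0+O(|\sigma|^{-n})$ with
$$\Theta_+(P_n)=\Theta_-(P_n)=0,\qquad \sigma^nb_n\to\mu,\qquad b_nD_\e\to L_\e.$$
\end{lemma}
\begin{proof}
By \eqref{parab},
$$\Theta_\e=c-\e eb-X_\e(0,0)+O(|P-P_0|^2).$$
The function $X_\e(0,0)$ is holomorphic and bounded on $\{|P-P_0|<\rho\}$, uniformly in $n$, and equals $y_n(u_\e)$ at $P_0$.
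Differentiating \eqref{rec} at $P_0$, with $x_0=x_{N_\e}=0$, we obtain
$$\partial_cX_\e=-\sum_{l=1}^{N_\e-1}\frac1{(f^l)'(\bar x_1)},\qquad
\partial_bX_\e=\sum_{l=1}^{N_\e-1}\frac{\bar x_{l-1}}{(f^l)'(\bar x_1)},$$
where $\bar x_0=0$.
By dominated convergence, these tend to $1-S$ and to
$$S'=\sum_{l\geq1}f^{l-1}(0)/(f^l)'(c_0),$$
for both signs.
Together with \eqref{yn}, this proves \eqref{affine}.

By (P1), the two limits in \eqref{affine} form an invertible affine map of $\C^2$.
Its zero has $b'=\mu$.
Hence the approximating holomorphic maps have zeros converging to it.
The last limit follows from \eqref{yn}.
\end{proof}

\subsection{Choice of the targets}

The size of $L_+$ will control the trapping region, and the phase $[\mu]$ will control the walls.

\begin{lemma}\label{lem_choice}
There is $\Lambda>0$, depending only on $c_0$, such that for every $\delta>0$ one can choose $u_+,u_-\in Z$ with
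$$|L_+|<\delta,\qquad |L_-|<\Lambda,\qquad [\mu]\in\mathcal{G}.$$
\end{lemma}
\begin{proof}
Fix $u_+\in Z$.
Take a small disc in $U_\beta\setminus\{\beta\}$ which meets $K_f$, and a univalent branch $w(u)$ of $\sqrt{\kappa_\beta(u)/a}$ on it.
By Lemma \ref{lem_phase} and (P3), the open set of $u$ in this disc with
\begin{equation}\label{goodu}
\bigl[w(u)/(2eaQ(u_+))\bigr]\in\mathcal{G}
\end{equation}
meets $K_f$.
Thus it contains a point $u\in Z$, which we fix.

For large $m$, define $d$ by $d^2=y_{2m}(u)-c_0$.
By \eqref{yn}, we can choose its sign so that $\sigma^md\to w(u)$.
Let $u_-$ be the point near $u_+$ with $f^{j(u_+)}(u_-)=d$.
Since $f(d)=y_{2m}(u)$, we have $u_-\in Z$.
As $m\to\infty$, the chain rule and \eqref{yn} give
$$\kappa_\beta(u_-)-\kappa_\beta(u_+)\sim\frac{d}{Q(u_+)},\qquad
Q(u_-)\sim Q(u_+)\cdot2d\cdot a\sigma^{2m}Q(u).$$
Consequently,
$$L_+\sim\frac d{2e}\to0,\qquad L_-\to\frac{\kappa_\beta(u)Q(u)}e,\qquad
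\sigma^m\mu\to\frac{w(u)}{2eaQ(u_+)}.$$
Set $\Lambda=|\kappa_\beta(u)Q(u)/e|+1$.
There are arbitrarily large $m$ with $[\sigma^m]$ as close to $1$ as we wish.
For such $m$, \eqref{goodu} implies $[\mu]\in\mathcal{G}$.
\end{proof}

\section{Proof of Theorem \ref{main_a}}

\subsection{Outline of the proof}

We take $u_\pm$ as in Lemma \ref{lem_choice}, with the constant $\delta$ given in Proposition \ref{prop_trap} below.
At $P_n$, both folds return to the critical point.
In Subsection \ref{connected} we show that a neighborhood of $P_n$ lies in $\M$.
In Subsection \ref{walls} we enlarge this neighborhood, letting each fold move in a puzzle piece $Y$.
On the boundary of the enlarged region, one of the folds lies on $\partial Y$.
Then either this fold or one of its companions escapes, and Escape Lemma applies.

We restrict $n$ to an infinite set along which $[\sigma^{n+1}]\to1$ in $\T$ and the functions $\gamma_{\e,n}$ converge to limits $\gamma_\e$.
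Choose $0<\eta<|\mu|/2$ so that $[\mu']\in\mathcal{G}$ whenever $|\mu'-\mu|\leq\eta$, and put
\begin{align*}
\mathcal{B}_n&=\{P:|P-P_n|\leq\eta|\sigma|^{-n}\},\\
\mathcal{V}_n&=\{P\in\mathrm{Int}(\mathcal{B}_n):|\Theta_\pm(P)|<|b_n|^2\}.
\end{align*}
For $P\in\mathcal{B}_n$ and $n$ large, we have $|b|\asymp|\sigma|^{-n}$ and $|P-P_0|=O(|\sigma|^{-n})$.
Moreover,
\begin{equation}\label{goodb}
\text{every limit point of $[b/\sigma]$, with $P\in\mathcal{B}_n$ and $n\to\infty$, belongs to $\mathcal{G}$.}
\end{equation}
The set $\mathcal{V}_n$ is an open neighborhood of $P_n$.
By \eqref{affine}, $b/b_n\to1$ uniformly on $\mathcal{V}_n$.

\subsection{Parameters with connected Julia sets}\label{connected}

\begin{proposition}\label{prop_trap}
There is $\delta>0$, depending only on $c_0$, with the following property.
If $|L_+|<\delta$ and $|L_-|<\Lambda$, then for all large $n$ and all $P\in\mathcal{V}_n$, every orbit in $K^-\setminus\mathrm{Int}(K^+)$ satisfies
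\begin{equation}\label{away}
|x_jx_{j-1}|\geq2|b|\qquad\text{for all }j.
\end{equation}
\end{proposition}
\begin{proof}
Put $R_0=4/\min\{|e|,|c_0|\}\geq2\sqrt2$ and fix $R\geq R_0$.
Consider an orbit with
$$|x_0|<R|b|,\qquad |x_{-2}|<4.$$
Since $x_{-1}^2=x_0-c+bx_{-2}$, the term $x_{-1}$ is close to $\e e$ for one sign $\e$, which we call the \emph{type} of the orbit at time $0$.
The number $h_\e(x_0)$ satisfies the same equation, with $x_{-2}$ replaced by a number of modulus less than $3$.
Hence $|x_{-1}-h_\e(x_0)|\leq7|b|/|e|$.

The critical point $\tau_0$ for the pair $(h_\e,X_\e(\cdot,0))$ satisfies $2\tau_0=bh_\e'(\tau_0)+\partial_\tau X_\e$.
As $n\to\infty$, we have $h_\e'(\tau_0)\to1/(2\e e)$, and $\partial_\tau X_\e/b\to1/(2c_0)$ by \eqref{dtau}.
So $|\tau_0|\leq R_0|b|$ for large $n$, whatever $u_\pm$ are.
Now \eqref{parab} gives
$$|x_1-X_\e(x_0,0)|\leq\Bigl(2+2(R+R_0)^2+\frac7{|e|}\Bigr)|b|^2\leq10R^2|b|^2.$$
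Since $D_\e b\to L_\e$ and $\gamma_\e'(0)=1$, it follows from \eqref{conv} that $x_1=X_\e(x_0,\zeta)$ for some $\zeta$ with
$$|\zeta|\leq30|L_\e|R^2|b|.$$
Thus the orbit follows $W_\e$, and $x_{N_\e}=\zeta$.
At time $N_\e$ it has type $+$, and $|x_{N_\e-2}|<4$.

Set
$$R_1=R_0+30\Lambda R_0^2,\qquad \delta=1/(30R_1).$$
An orbit of type $-$ with $|x_0|<R_0|b|$, and an orbit of type $+$ with $|x_0|<R_1|b|$, both return with type $+$ and $|\zeta|<R_1|b|$.
By repetition, every orbit with $|x_0|<R_0|b|$ and $|x_{-2}|<4$ is forward bounded.
These conditions are open, so such an orbit lies in $\mathrm{Int}(K^+)$.

Finally, suppose that an orbit in $K^-$ has $|x_jx_{j-1}|<2|b|$.
One of the two factors, say $x_i$, has modulus less than $\sqrt{2|b|}$.
By (F1), all earlier terms have modulus at most $3$.
So $x_{i-1}$ is close to $\pm e$ and $x_{i+1}$ is close to $c_0$.
The other factor is one of these two, and hence $|x_i|<R_0|b|$.
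Therefore the orbit lies in $\mathrm{Int}(K^+)$.
\end{proof}

By \eqref{rec}, along an orbit satisfying \eqref{away} we have
\begin{equation}\label{cone}
|\xi_j|\geq|x_{j-1}||\xi_{j-1}|\quad\Longrightarrow\quad|\xi_{j+1}|\geq\tfrac32|x_j||\xi_j|.
\end{equation}

\begin{proposition}\label{prop_conn}
For all large $n$, $\mathcal{V}_n\subset\M$.
\end{proposition}
\begin{proof}
Take an orbit in $W^u(\beta_P)\setminus K^+$ and a non-zero vector tangent to $W^u(\beta_P)$ along it.
In the far past, $x_{j-1}$ is close to $\beta$ and $\xi_j/\xi_{j-1}$ is close to $2\beta$.
By Proposition \ref{prop_trap} and \eqref{cone}, we get $\xi_j\neq0$ and $|\xi_j|\geq|x_{j-1}||\xi_{j-1}|$ for all $j$.

The value of $2\partial G^+$ on our vector at time $0$ is $\lim_{j\to\infty}2^{-j}\xi_j/x_j$.
The ratio of two consecutive terms of this sequence is
$$\frac{x_j(2x_j-b\xi_{j-1}/\xi_j)}{2x_{j+1}}=1+O(|x_j|^{-1})\qquad(j\to\infty).$$
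No term vanishes and $\sum_{j\geq 0}|x_j|^{-1}<\infty$, so the limit is not zero.
Thus $G^+$ has no critical point on $W^u(\beta_P)\setminus K^+$, and Theorem \ref{thm_BS} applies.
\end{proof}

\subsection{Construction of the walls}\label{walls}

Put $T_\e=D_\e\Theta_\e$.
By \eqref{yn} and \eqref{affine}, the map $(T_+,T_-)$ converges to a linear isomorphism in the coordinate $\sigma^n(P-P_n)$.
Hence there is $r>0$ such that
\begin{equation}\label{bdry}
\max\{|T_+|,|T_-|\}\geq2r\quad\text{on }\partial\mathcal{B}_n
\end{equation}
for all large $n$.
Let $\rho$ be the constant of Lemma \ref{lem_track} for the tracks $W_\pm$.
Fix $Y$ as in (P2), so small that $\mathrm{Cl}(Y)\subset\{|\zeta|<\rho\}$, that $|\gamma_\pm|<r$ on $\mathrm{Cl}(Y)$, and that the pullbacks of $Y$ to $u_\pm$ lie in $U_\beta$.

Near the points of $V=\partial Y\cap K_f$ we need a more accurate position of the fold than $T_\e$.
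For $v\in V$, the orbit of $g_{\e,n}(v)$ follows $W_\e$, passes through $v$, and then lands on $\alpha$.
It does not meet $0$, since the orbit of $0$ avoids $\alpha$.
These orbits are forward tracks $W_{\e,v}$ with common constants.
Let $X_{\e,v}(\tau)$ be the associated function, and put
$$\Theta_{\e,v}=\Theta(h_\e,X_{\e,v}).$$
The uniqueness in Lemma \ref{lem_track} gives $X_{\e,v}(\tau)=X_\e(\tau,v+o(1))$, uniformly in $\tau$ and $P\in\mathcal{B}_n$.
By \eqref{compare} and \eqref{conv},
$$D_\e\Theta_{\e,v}+\gamma_{\e,n}(v)-T_\e\longrightarrow0\quad\text{uniformly on }\mathcal{B}_n.$$
For each $\e$, choose continuous functions $\chi_{\e,v}:\C\to[0,1]$ $(v\in V)$ with disjoint supports, such that $\chi_{\e,v}=1$ near $\gamma_\e(v)$.
Define a continuous function on $\mathcal{B}_n$ by
$$t_\e=T_\e+\sum_{v\in V}\chi_{\e,v}(T_\e)\bigl(D_\e\Theta_{\e,v}+\gamma_{\e,n}(v)-T_\e\bigr).$$
Then $t_\e-T_\e\to0$ uniformly.

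\begin{proposition}\label{prop_wall}
For all large $n$, no $P\in\mathcal{B}_n\cap\M$ satisfies $t_\e(P)\in\gamma_{\e,n}(\partial Y)$ for either sign $\e$.
\end{proposition}
\begin{proof}
Suppose that, for one $\e$ and infinitely many $n$, there are $P\in\mathcal{B}_n\cap\M$ and $\zeta_n\in\partial Y$ with $t_\e(P)=\gamma_{\e,n}(\zeta_n)$.
We pass to subsequences freely.
Assume that $\zeta_n\to\zeta_\infty$, so that $T_\e(P)\to\gamma_\e(\zeta_\infty)$.
If $\zeta_\infty\notin V$, then $\zeta_\infty\notin K_f$, and Escape Lemma for $W_\e$ gives a contradiction.

So let $\zeta_\infty=v\in V$.
For large $n$ we have $\chi_{\e,v}(T_\e(P))=1$, and therefore
\begin{equation}\label{exact}
\Theta_{\e,v}(P)=g_{\e,n}(\zeta_n)-g_{\e,n}(v).
\end{equation}
Let $l_v$ be the first time with $f^{l_v}(v)=\alpha$.
Let $D'$ be the derivative along $W_{\e,v}$ up to its first arrival at $\alpha$.
Then $|D'|\asymp|\sigma|^n\asymp|b|^{-1}$.

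Given integers $l_n\to\infty$ with $l_n=O(n)$, cut $W_{\e,v}$ off $l_n$ steps after this arrival.
We obtain finite tracks with common constants, last point $\alpha$ and length $O(n)$.
Denote their data by $\hat X,\hat D,\hat g,\hat\gamma_n$.
Let $\hat\rho$ be the constant of Lemma \ref{lem_track} for them, taken smaller than the radius of the linearizing disc at $\alpha$.
It does not depend on $(l_n)$.
We have $\hat D=D'\lambda^{l_n}$.
The branch $\hat g$ is $g_\alpha^{l_n}$ followed by a map which is univalent on a fixed disc, so $\hat\gamma_n\to\kappa_\alpha$ by Koebe's distortion theorem.
Furthermore, $X_{\e,v}(\tau)=\hat X(\tau,\alpha+o(1))$ by uniqueness.
Thus \eqref{compare} and \eqref{conv} show that
$$\hat D\bigl(\Theta(h,X_{\e,v})-\Theta(h,\hat X(\cdot,\alpha))\bigr)\to0$$
for $h=h_\e$ and for each $h=h_{\e,k}$.
By Escape Lemma, we reach a contradiction once we find such $h$ and $l_n$ with
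\begin{equation}\label{goal}
D'\lambda^{l_n}\Theta(h,X_{\e,v})\longrightarrow\kappa_\alpha(\zeta_*),\qquad
\zeta_*\notin K_f,\quad|\zeta_*-\alpha|<\hat\rho.
\end{equation}
After passing to a subsequence, one of the following two cases occurs.

\smallskip
\emph{Case 1: there is $k$ such that $|\Theta_{\e,v}(P)|\geq|b|^k$ for all $n$.}
We take $h=h_\e$.
By \eqref{exact}, $\zeta_n\neq v$ and $\log(1/|\zeta_n-v|)=O(n)$.
Let $l_n$ be the first $l$ such that
$$|f^{l_v+l}(\zeta_n)-\alpha|\geq\hat\rho/(4|\lambda|).$$
Then $l_n\to\infty$ and $l_n=O(n)$, and the point $\zeta_n'=f^{l_v+l_n}(\zeta_n)$ is within $\hat\rho/2$ of $\alpha$.
By (P2), it lies on one of the external rays landing at $\alpha$.
Hence a subsequence converges to a point $\zeta_*\neq\alpha$ on one of these rays, and $\zeta_*\notin K_f$.
Since $\hat g(\zeta_n')=g_{\e,n}(\zeta_n)$ and $\hat g(\alpha)=g_{\e,n}(v)$, equation \eqref{exact} reads
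$$\hat D\,\Theta_{\e,v}(P)=\hat\gamma_n(\zeta_n').$$
This gives \eqref{goal}.

\smallskip
\emph{Case 2: $\Theta_{\e,v}(P)=o(|b|^k)$ for every $k$.}
By Lemma \ref{lem_comp}, for each fixed $k\geq2$,
$$\Theta(h_{\e,k},X_{\e,v})=C_{\e,k}(b/\sigma)^k(1+o(1)).$$
We may assume that $[D']\to w$ and $[b/\sigma]\to\omega$ in $\T$.
By \eqref{goodb}, $\omega\in\mathcal{G}$.
Lemma \ref{lem_phase} provides $k\geq2$ with $w[C_{\e,k}]\omega^k\in\mathcal{E}$.
This class equals $[\kappa_\alpha(\zeta_*)]$ for some $\zeta_*\notin K_f$ with $|\zeta_*-\alpha|<\hat\rho$.
Take $h=h_{\e,k}$.
Then
$$[D'\Theta(h,X_{\e,v})]\to[\kappa_\alpha(\zeta_*)],$$
which means that the limit in \eqref{goal} holds for suitable integers $l_n$.
Since $|D'\Theta(h,X_{\e,v})|\asymp|\sigma|^{-(k-1)n}$, these integers satisfy $l_n\to\infty$ and $l_n=O(n)$.

Both cases are impossible, and the proposition follows.
\end{proof}

\subsection{Proof of Theorem \ref{main_a}}

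\begin{proof}[Proof of Theorem \ref{main_a}]
Choose $c_0$ as in Setting \ref{set} with $P_0\in\mathrm{Int}(\mathcal{N})$.
For large $n$, we have $\mathcal{B}_n\subset\mathcal{N}\cap\{0<|b|<1/4\}$.
Define
$$\mathcal{U}=\{P\in\mathcal{B}_n:\ t_+(P)\in\gamma_{+,n}(Y),\ t_-(P)\in\gamma_{-,n}(Y)\}.$$
By \eqref{bdry} and the choice of $Y$, the closure of $\mathcal{U}$ lies in $\mathrm{Int}(\mathcal{B}_n)$, and $\mathcal{U}$ is open.
At any point of $\partial\mathcal{U}$, one of the two values $t_\e$ belongs to $\gamma_{\e,n}(\partial Y)$.
So $\partial\mathcal{U}\cap\M=\emptyset$ by Proposition \ref{prop_wall}.
Since $\M\cap\mathcal{B}_n$ is closed, $\mathcal{U}\cap\M$ is compact.

On $\mathcal{V}_n$, the functions $t_\pm$ tend uniformly to $0$, which is an interior point of $\gamma_\pm(Y)$.
By Proposition \ref{prop_conn}, it follows that
\begin{equation}\label{inside}
\mathcal{V}_n\subset\mathcal{U}\cap\M
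\end{equation}
for large $n$.
Thus the component of $\M$ containing $P_n$ is a compact subset of $\mathcal{U}$ with non-empty interior.
Each such component has positive distance from the line $b=0$, while $b_n\to0$.
Hence infinitely many of them are distinct.
\end{proof}

\section{Proof of Theorem \ref{main_b}}

We use the following consequence of the main results of Lyubich and Peters.

\begin{theorem}[\cite{LP}]\label{thm_LP}
Suppose that $0<|b|<1/4$ and that $H_{c,b}$ has a dominated splitting on $J$.
If no periodic point has a multiplier which is a root of unity, then $H_{c,b}$ is uniformly hyperbolic on $J$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main_b}]
Let $P\in\mathcal{V}_n$ with $n$ large.
Since $J\subset K^-\setminus\mathrm{Int}(K^+)$, Proposition \ref{prop_trap} applies to all orbits in $J$.
In particular, $y\neq0$ at every point $(x,y)\in J$.
By \eqref{cone}, the continuous cone field $\{|dx|\geq|y||dy|\}$ on $J$ is mapped strictly into itself.
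Hence $H_P$ has a dominated splitting on $J$.

Fix a period and a root of unity.
The parameters having a periodic point of this period with this multiplier form a constructible subset of $\C\times\C^*$.
It misses the non-empty open set of horseshoe parameters, so it lies in an algebraic curve.
Countably many curves cannot cover $\mathcal{V}_n$.
By Theorem \ref{thm_LP}, $\mathcal{V}_n$ meets a hyperbolic component $\mathcal{H}$.

The maps in $\mathcal{H}$ are topologically conjugate on their Julia sets, see \cite{BS1,BV}.
So \eqref{inside} gives $\mathcal{H}\subset\M$.
The connected set $\mathcal{H}$ meets $\mathcal{U}$ and misses $\partial\mathcal{U}$, and therefore lies in $\mathcal{U}$.
Letting $n\to\infty$, we obtain infinitely many such components.
\end{proof}

\appendix

\section{Proof of Lemma \ref{lem_track}}

The unknowns are the numbers $z_j=x_j-\bar x_j$, where $1\leq j<N$ in (i), $j\geq1$ in (ii), and $j\leq-1$ in (iii).
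For these indices, \eqref{rec} reads
$$z_{j+1}-2\bar x_jz_j=z_j^2+(c-c_0)-bx_{j-1}.$$
Move the prescribed terminal value, which is $\zeta-\bar x_N$ in (i) and $\tau$ in (iii), to the right-hand side.
The remaining left-hand side is a linear operator $\mathcal{L}$ on bounded sequences.
By the definition of a track, it is invertible, with
$$(\mathcal{L}^{-1}p)_j=-\sum_{l\geq j}\frac{p_l}{(f^{l-j+1})'(\bar x_j)},\qquad
\|\mathcal{L}^{-1}\|\leq\frac A{\theta-1}.$$
At $z=0$, the right-hand side is bounded by a constant times the sum of $|P-P_0|$ and the modulus of the terminal value.
Its Lipschitz constant in $z$ is at most $2\|z\|+|b|$.
Choose $C$ large, and then $\rho$ small.
The contraction principle on the ball of radius $3C\rho$ gives existence, uniqueness, holomorphic dependence and the stated bounds.
It also shows that, in (i), $x_j=x_j^0+O(|P-P_0|)$, where $(x_j^0)$ is the solution at $P_0$.
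This solution is the orbit of $g(\zeta)$ under $f$.
We take $\rho$ so small that all the unknown terms $x_j$ stay uniformly away from $0$.

The derivatives with respect to $\zeta$ and $\tau$ are the unique bounded solutions of the second equation in \eqref{rec} with the corresponding boundary values.

For $\partial_\zeta$, we have $\xi_0=0$ and $\xi_N=1$.
The ratios $r_j=\xi_{j+1}/\xi_j$ are given by $r_1=2x_1$ and $r_j=2x_j-b/r_{j-1}$.
By induction,
$$r_j=2x_j+O(b)=2x_j^0(1+O(|P-P_0|)).$$
Since $\partial_\zeta X=1/(r_1\cdots r_{N-1})$, this proves \eqref{dzeta}.

For $\partial_\tau$, we have $\xi_0=1$, and $\xi_N=0$ in case (i).
The system
$$s_j=\frac{b}{2x_j-s_{j+1}},$$
with $s_N=0$ in case (i), has a solution $s_j=O(b)$ by the contraction principle.
Then $\xi_j=s_1\cdots s_j$ is the required bounded solution.
Hence $\partial_\tau X=s_1$, which proves \eqref{dtau}.
\qed

\end{document}
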